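\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb C\mathrm P}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\spd}{\operatorname{sp}}
\newcommand{\emb}{\rightsquigarrow}
\newtheorem{theor}{Theorem}
\newtheorem{lem}[theor]{Lemma}

\begin{document}

\title[Ball packings of Hermitian symmetric spaces]{Symplectic ball packings of quadrics and of Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Loi, Mossa and Zuddas found the largest symplectic ball in an irreducible Hermitian symmetric space of compact type. We treat any number of balls of arbitrary sizes. The main result concerns the complex quadric of dimension $n\ge10$, normalized so that lines have area one. Closed balls of capacities $a_1\ge a_2\ge\cdots$ pack it if and only if $a_1<1$, $a_1+a_2+a_3<2$ and $\sum a_i^n<2$. This leads to a solution of the packing problem for all irreducible Hermitian symmetric spaces of compact type and their dual Cartan domains, except for the quadrics of dimensions $3$ to $9$ and their duals.
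\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let
\[B(a)=\{z\in\C^n \mid \pi|z|^2\le a\}\]
be the closed ball of capacity $a$ in $(\C^n,\omega_0)$. The balls $B(a_1),\dots,B(a_N)$ \emph{pack} a $2n$-dimensional symplectic manifold if they have neighbourhoods which embed symplectically into it with disjoint images. The supremum of the possible capacities for $N=1$ is the Gromov width $c_G$.

Let $M$ be an irreducible Hermitian symmetric space of compact type (HSSCT) and let $\Omega\subset\C^n$ be the dual Cartan domain. Loi, Mossa and Zuddas \cite[Theorems 1 and 4]{LMZ}, extending work of Lu \cite{Lu} on Grassmannians, proved that
\begin{equation}\label{lmz}
c_G(M,\omega_{FS})=c_G(\Omega,\omega_0)=\pi,
\end{equation}
where $\omega_{FS}$ gives area $\pi$ to the generator of $H_2(M,\mathbb Z)$. The Gromov width has since been computed for all rational and all regular coadjoint orbits of compact simple groups \cite{CC,FLP,AHLL}.

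Packings by several balls are well understood in real dimension four, through work starting with \cite{Gr,MP,Bi97}. In higher dimensions most results concern equal balls. By Buse and Hind \cite{BH}, any sufficiently large number of equal balls fills $M$ up to arbitrarily small volume. By Kaveh \cite{Ka}, so do $d$ equal balls, where $d$ is the degree of $M$ (see also \cite{WN}). For unequal balls, Siegel and Yao \cite{SY} conjectured that packings of a ball of real dimension at least six are obstructed only by the volume and by Gromov's two-ball inequality. This was recently proved by OpenAI \cite{OAI}, and it settles the case $M=\CP^n$.

The construction of \cite{OAI} puts the balls in a tubular neighbourhood of a curve of positive genus, and the tube has to be wider than the balls. Quadrics present a difficulty for this method. A curve of positive genus on a quadric has a secant or tangent line lying on the quadric. This limits the width of a K\"ahler tube to one half of the area of a line, whereas we shall have to pack exponentially many balls of up to two thirds of that area. The main aim of this paper is to construct packings in this range.

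\section{Statements of the main results}

From now on $M$ carries the form $\omega=\omega_{FS}/\pi$ and $\Omega$ carries $\omega_0/\pi$, so both have Gromov width $1$. We put $d=\int_M\omega^n$. Capacities are ordered as $a_1\ge\dots\ge a_N>0$, and $a_i=0$ for $i>N$. The quadric $Q_n\subset\CP^{n+1}$ has $d=2$, and its dual domain is the Lie ball.

\begin{theor}\label{main}
Let $n\ge10$. The following are equivalent:
\begin{enumerate}
\item[(a)] $B(a_1),\dots,B(a_N)$ pack $Q_n$;
\item[(b)] $B(a_1),\dots,B(a_N)$ pack the $n$-dimensional Lie ball;
\item[(c)] $a_1<1$, \ $a_1+a_2+a_3<2$ \ and \ $\sum_i a_i^n<2$.
\end{enumerate}
If $a_3\le1/2$, the equivalence holds for all $n\ge5$. Condition {\rm(c)} is necessary for all $n\ge3$.
\end{theor}

\begin{theor}\label{main2}
Let $M$ be an irreducible HSSCT of complex dimension $n\ge3$, not isomorphic to one of $Q_3,\dots,Q_9$. Then $M$ and $\Omega$ are packed by the same collections of balls, namely those with $\sum_i a_i^n<d$ and
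\[
\begin{cases}
a_1+a_2<1 & \text{if } M=\CP^n,\\
a_1<1,\quad a_1+a_2+a_3<2 & \text{if } M=Q_n,\\
a_1<1 & \text{otherwise.}
\end{cases}
\]
\end{theor}

For these spaces, \eqref{lmz} is the case $N=1$. The first line of Theorem \ref{main2} is the theorem of \cite{OAI}. The third is obtained by adapting the method of \cite{OAI} to a linear section of $M$. The second line requires a different construction, which we state as an embedding theorem valid in every dimension.

Write $n=m+1$. On $\C^m\times\C\ni(z,w)$ we use the actions $p_i=\pi|z_i|^2$ and $y=\pi|w|^2$, with angles $\theta_i$ and $t$ in $\T=\R/\mathbb Z$. For a function $f\ge0$ on $\R^m_+=[0,\infty)^m$ and a convex polytope $P\subset\R^n$ let
\[X(f)=\{y<f(p)\}\subset\C^n,\qquad \T_P=\Int P\times\T^n .\]
Let $e_i$ be the standard basis vectors and let $S(u_1,\dots,u_r)\subset\R^r$ be the simplex with vertices $0,u_1e_1,\dots,u_re_r$. We write $X\emb Y$ if $(X,\omega_X)$ embeds symplectically into $(Y,\lambda\omega_Y)$ for every $\lambda>1$. This relation is transitive and compatible with disjoint unions.

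\begin{theor}\label{main3}
Let $k\ge0$ be an integer and let $P\subset\R^n_+$ be a convex polytope containing $S(1,u_2,\dots,u_m,k+4)$, where $u_i>0$. Let $f\ge0$ be a convex piecewise affine function on $\R^m_+$ vanishing outside $S(1,u_2,\dots,u_m)$. If
\[2f(e_1/2)\le k\qquad\text{and}\qquad\int f\le\vol P,\]
then $X(f)\emb\T_P$.
\end{theor}

The proof of Theorem \ref{main3} uses the comparison lemma of \cite{OAI}, but no surface of positive genus. The handle is replaced by four half turns of the $z_1$-plane, each of which exchanges the two halves of a disc. The domain $X(f)$ may cross the wall between the halves, and the inequality $2f(e_1/2)\le k$ is all that is needed there. To deduce Theorem \ref{main}, we change both the balls and the quadric by volume preserving moves until this inequality holds. The dimension bound comes from this step.

Section \ref{toric} describes the moves. Section \ref{ham} contains the half turn construction. In Section \ref{model} we find suitable models inside a Cartan domain, and in Section \ref{proofs} we prove the three theorems.

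\section{Toric domains, rearrangement and shaking}\label{toric}

\noindent{\bf Definitions and notation.}
Put $|p|=\sum p_i$, $p=(p_1,p')$ and $x_+=\max(x,0)$. We denote the moment map by $\mu$, and call a function \emph{toric} if it depends only on the actions. Smooth objects on compact sets are understood to be defined on neighbourhoods.

A \emph{lower polytope} is a compact set of the form
\[P=\{\xi\in\R^r_+\mid\langle\nu,\xi\rangle\le1\ \text{for all }\nu\in\mathcal F\},\]
with $\mathcal F\subset\R^r_+$ finite. Equivalently, it is a full-dimensional convex polytope in $\R^r_+$ which is stable under decreasing the coordinates. It is \emph{strict} if all entries of all $\nu$ are positive. The \emph{outer boundary} $\partial_+P$ is the part of $P$ where some $\langle\nu,\xi\rangle$ equals $1$. We set $P^\circ=P\setminus\partial_+P$ and $X_P=\mu^{-1}(P^\circ)\subset\C^r$.

We use Traynor's trick \cite{Tr,Sch}. For every disc $D\subset\C$ centred at $0$ and every $\delta>0$ there is an area preserving embedding
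\begin{equation}\label{tray}
(\hat y,\hat t):D\to(0,\infty)\times(0,1),\qquad \hat y(\zeta)\le\pi|\zeta|^2+\delta .
\end{equation}
Applied in every coordinate, it gives $X_P\emb\T_P$ for lower polytopes. The region under the graph of $\sum_i(a_i-|p|)_+$ is tiled by the simplices
\[\Big\{\sum_{l<i}(a_l-|p|)\le y\le\sum_{l\le i}(a_l-|p|)\Big\},\]
which are integral affine images of $S(a_i,\dots,a_i)$. Hence
\begin{equation}\label{balls}
\bigsqcup_iB(a_i)\emb X\Big(\sum_i(a_i-|p|)_+\Big).
\end{equation}

\medskip
\noindent{\bf Families of planar maps.}
Consider the product of $\C\ni\zeta$ with $\C^{m-1}$ or with $\C^{m-1}\times\R\times\T$, and let $c$ denote the actions on the second factor. An isotopy is \emph{sliced} if it is generated by a compactly supported Hamiltonian $F_t(\zeta,c)$. It preserves $c$, commutes with the flows of functions of $c$, and acts on $\zeta$ by the planar flow of $F_t(\cdot,c)$. The next two lemmas are variants of the planar lemmas in \cite[Section 2]{OAI}.

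\begin{lem}\label{ext}
Let $c$ range over a compact convex set $C$. Let $i^0_c,i^1_c$ be two smooth families of area preserving embeddings of a closed disc, or of a disjoint union of two closed discs, into $\{\pi|\zeta|^2<\rho(c)\}$. The areas of the discs and $\rho$ may depend continuously on $c$. Then there is a sliced isotopy, supported in $\{\pi|\zeta|^2<\rho(c)\}$, whose end map $\chi$ satisfies $\chi_c\circ i^0_c=i^1_c$ for $c\in C$.
\end{lem}

\begin{proof}
Enlarge $C$ and the discs slightly, and decrease $\rho$, so that all areas are smooth in $c$. The set $C$ is contractible and the space of orientation preserving embeddings is connected. Isotopy extension therefore gives a smooth family of compactly supported isotopies of the ambient disc whose end maps take $i^0_c$ to $i^1_c$. Moser's argument on the complement of the embedded discs, which is connected, makes the end maps area preserving. Moser's argument on the ambient disc then makes the isotopies area preserving, hence Hamiltonian, without changing their ends. Finally, cut off the Hamiltonians outside the original set $C$.
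\end{proof}

Let $Q\subset\R\times\R^r$ be a convex polytope with chords $I(c)=\{q\mid(q,c)\in Q\}$, and let $G$ be continuous and convex on $Q$. Define
\begin{gather*}
Q^*=\{(q,c)\mid I(c)\ne\emptyset,\ 0\le q\le|I(c)|\},\\
G^*(q,c)=\min_{[l,\,l+q]\subset I(c)}\max\{G(l,c),G(l+q,c)\}.
\end{gather*}
On each chord $G^*$ is the increasing rearrangement of $G$, so $\int G^*=\int G$. The set $Q^*$ is a projection of a convex polytope, and $G^*$ is a partial minimum of a continuous convex function on that polytope. Thus $G^*$ is convex and lower semicontinuous. Convex functions on polytopes are upper semicontinuous, so $G^*$ is continuous.

\begin{lem}\label{rear}
Let $\delta,\eta>0$. Over $\{c\mid|I(c)|\ge\delta\}$ there is a smooth family of area preserving embeddings
\[i_c:\{\pi|\zeta|^2\le|I(c)|-\delta\}\to\Int I(c)\times(0,1)\]
such that $G(\operatorname{pr}_1i_c(\zeta),c)\le G^*(\pi|\zeta|^2,c)+\eta$.
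\end{lem}

When $I(c)\subset\R_+$, we regard the target as a slit annulus in $\C$.

\begin{proof}
Choose $\delta'<\delta$ such that $G^*(q+\delta',c)\le G^*(q,c)+\eta/4$ wherever both sides are defined. Choose a smooth convex $\tilde G$ within $\eta/4$ of $G$, and intervals $(\alpha(c),\beta(c))\subset I(c)$ which depend smoothly on $c$ and nearly fill $I(c)$. On $(\alpha,\beta)\times(0,1)$ consider
\[g_c(q,t)=\tilde G(q,c)+\epsilon\Big(\frac1{q-\alpha}+\frac1{\beta-q}+\frac1t+\frac1{1-t}\Big).\]
We have $G\le g_c+\eta/4$. For small $\epsilon$ and sufficiently long intervals, $g_c\le G+\eta/2$ outside a subset of $I(c)\times(0,1)$ of area less than $\delta'$. So the sublevel set of $g_c$ of area $q\le |I(c)|-\delta$ has level at most $G^*(q+\delta',c)+\eta/2$. On this set $G\le G^*(q,c)+\eta$.

The function $g_c$ is proper with positive definite Hessian. The Morse lemma with parameters, the gradient flow and a radial rescaling give a smooth family of diffeomorphisms taking centred discs to sublevel sets of the same area. The pulled back area density $\varrho$ has mean $1$ on every centred circle. Hence $\varrho-1=\partial_\theta h$, with the smooth function
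\[h(\zeta)=\int_0^1s\,(\varrho-1)(e^{2\pi is}\zeta)\,ds .\]
Moser's argument with the primitive $-h\,d(\pi|\zeta|^2)$ corrects the density and preserves the circles.
\end{proof}

\medskip
\noindent{\bf Shaking the target.}
Let $v=e_i$, or $v=e_i-je_n$ with $i<n$ and $j$ a positive integer. For a convex polytope $P\subset\R^n_+$, let $\Sh_vP$ be obtained by sliding every chord parallel to $v$ along its line until it starts on $\{\xi_i=0\}$. This is Blaschke's shaking. For its use in toric degenerations see \cite{Pa}.

After a unimodular change of coordinates $\Sh_vP$ is $P^*$. It is a convex polytope in $\R^n_+$ of the same volume as $P$, and it is monotone in $P$. It contains the projection of $P$ along $v$ to $\{\xi_i=0\}$. It also contains every segment in $P$ which starts on that hyperplane and has direction $v$. In particular,
\begin{equation}\label{simplex}
\Sh_{e_i-je_n}S(\dots,u_i,\dots,K)=S(\dots,K/j,\dots,ju_i)\quad\text{if }ju_i\ge K.
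\end{equation}

\begin{lem}\label{shake}
{\rm(i)} $\T_{\Sh_vP}\emb\T_P$.

{\rm(ii)} Shaking successively along $e_1,\dots,e_n$ produces a lower polytope.

{\rm(iii)} If $P$ is a lower polytope, so is $\Sh_{e_1-je_n}P$, and its outer facets satisfy $\nu_1\ge j\nu_n$.
\end{lem}

\begin{proof}
(i) We may assume $\Sh_vP=P^*$, and it is enough to embed compact subsets of $\T_{P^*}$. Such a subset lies in $\{q\le|I(c)|-3\delta\}$ for some $\delta>0$. Combine $q$ and its angle into $\zeta\in\C$, let $\vartheta$ be the angles of $c$, and choose a smooth $\alpha$ with $0<\alpha(c)-\min I(c)<\delta$. Then
\[(\zeta,c,\vartheta)\mapsto\big(\alpha(c)+\hat y(\zeta),\ \hat t(\zeta),\ c,\ \vartheta-\hat t(\zeta)\nabla\alpha(c)\big)\]
is a symplectic embedding into $\T_P$.

(ii) Shaking along $e_i$ gives stability under decreasing $\xi_i$. The later shakings keep this property, because the relevant chords are nested.

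(iii) A point $(q,p',y)\in\R^n_+$ lies in the shaken polytope if and only if, for some $l\ge0$, both $(l,p',y+jq-jl)$ and $(l+q,p',y-jl)$ lie in $P$. If we decrease $q$ or $p'$, the same $l$ works. If we decrease $y$ to $y'$, then $\min(l,y'/j)$ works. The shaken polytope is stable under sliding along $-e_1+je_n$ as far as $p_1=0$, and this gives $\nu_1\ge j\nu_n$.
\end{proof}

\medskip
\noindent{\bf Flattening the source.}
The next lemma lowers a convex function almost to the height of a simplex of the same volume. It allows us to treat all distributions of capacities at once.

\begin{lem}\label{flat}
Let $f\ge0$ be a nonzero convex piecewise affine function on $\R^m_+$ vanishing outside $S(u_1,\dots,u_m)$. There is a function $\hat f$ with the same properties and the same integral such that $X(f)\emb X(\hat f)$ and
\[\hat f(0)\le\frac{n!\int f}{u_1\cdots u_m}+u_1+\dots+u_m .\]
\end{lem}

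\begin{proof}
Note that $f$ is nonincreasing in every variable. Let $j\ge f(0)/u_1$ be an integer. Shaking the epigraph of $f$ along $e_1-je_n$ gives the epigraph of
\[f^\#(q,p')=\min_{l\ge0}\max\{f(l,p')+j(l-q),\ f(l+q,p')+jl\}.\]
This function is nonnegative, convex, piecewise affine and nonincreasing in every variable, and $\int f^\#=\int f$. Taking $l=0$ shows that $f^\#(0,p')\le f(0,p')$ and $f^\#(u_1e_1)=0$. So $f^\#$ vanishes at every $u_ie_i$, and hence outside the simplex. The formula also shows that $f^\#+jp_1$ is nondecreasing in $p_1$. Moreover, if $f+j'p_i$ is nondecreasing in $p_i$ for some $i\ne1$, then so is $f^\#+j'p_i$.

We claim that $X(f)\emb X(f^\#)$. On $\{w\ne0\}$ use the symplectic coordinates $\zeta=e^{-2\pi ijt}z_1$, $c=y+jp_1$, $t$, $z_2,\dots,z_m$, in which $\pi|\zeta|^2<c/j$. Let $I=I(c,p')\subset[0,c/j]$ be the chord of the epigraph of $f$. Restrict $(c,p')$ to a box containing all its values on $X(f)$. Lemmas \ref{rear} (with $G=0$) and \ref{ext} give a sliced map $\chi$ which, whenever $|I|\ge\delta$, sends $\{p_1\le|I|-\delta\}$ into $\{p_1\in I\}$. It extends by the identity to $\C^n$.

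Every point of $\chi^{-1}(X(f))$ then satisfies $p_1>|I|-\delta$, and its line meets $\{y<f^\#\}$. So its moment image is within $(j+1)\delta$ of $\{y<f^\#\}$. Letting $\delta\to0$ proves the claim.

The same move is available in each direction. A \emph{round} consists of computing $j_i=\lceil f(0)/u_i\rceil$ and then making the $m$ moves with these integers. This is allowed because the value at $0$ never increases. The positive integers $j_i$ do not increase from one round to the next, so some round leaves them all unchanged. Let $\hat f$ be the result of that round and put $L=\hat f(0)$. Then $\hat f\ge L-\sum j_ip_i$ and $j_i<L/u_i+1$. Therefore
\[n!\int f\ge\frac{L^n}{\prod j_i}\ge\frac{L\prod u_i}{\prod(1+u_i/L)}\ge\Big(L-\sum u_i\Big)\prod u_i .\qedhere\]
\end{proof}

\section{Positive Hamiltonians and half turns}\label{ham}

\noindent{\bf The comparison lemma.}
The following lemma and its fixed point proof are due to OpenAI \cite[Section 2]{OAI}. We need a compactly supported version, so we give the argument.

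\begin{lem}\label{comp}
Let $\Delta\subset\R^m_+$ be a strict lower polytope. Let $H$ be continuous and concave on $\Delta$, with $\int H\ge0$ and $H\ge0$ on $\partial_+\Delta$. For every $\eta>0$ there are a smooth toric function $G$ and $\psi\in\Ham(X_\Delta)$ such that
\[G\circ\psi-G\le H+\eta .\]
\end{lem}

\begin{proof}
Let $\mathcal R_i$ be the operation $G\mapsto G^*$ in the variable $p_i$, and let $\mathcal R=\mathcal R_m\cdots\mathcal R_1$. It acts on continuous convex functions on $\Delta$. It is positively homogeneous, preserves integrals and maxima, and does not increase uniform distances. Since $\Delta$ is a lower polytope, the formula for $G^*$ shows that $\mathcal RG$ is nondecreasing in every variable.

For $0<\epsilon<1$ let $v$ be the fixed point of the contraction
\[v\mapsto\mathcal R\big((1-\epsilon)v-\epsilon H\big).\]
Then $\|v\|_\infty\le\|H\|_\infty$ and $\int v=-\int H\le0$, so $v(0)=\min v\le0$. Suppose that $\bar v=\max v\ge\eta/2$. At a maximum point $p^*$ of $(1-\epsilon)v-\epsilon H$ we have
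\[H(p^*)\le-\bar v,\qquad v(p^*)\ge\bar v-2\epsilon\|H\|_\infty .\]
The first inequality gives $p^*\in\rho\Delta$ for some $\rho<1$ independent of $\epsilon$. By convexity $v(p^*)\le\rho\bar v$, which contradicts the second inequality for small $\epsilon$. So $v<\eta/2$, and the convex function $G=(1-\epsilon)v/\epsilon-H$ satisfies
\[\mathcal RG=v/\epsilon=G+H+v\le G+H+\eta/2 .\]

For any continuous convex $G'$ and $\eta'>0$, Lemmas \ref{rear} and \ref{ext} give $\psi_i\in\Ham(X_\Delta)$, sliced in the $i$-th variable, with $G'\circ\psi_i\le\mathcal R_iG'+\eta'$ where $p_i\le|I|-\delta$. For small $\delta$ this also holds at the remaining points, since there $\mathcal R_iG'$ is within $\eta'$ of the maximum of $G'$ on the chord. Apply this to $G,\mathcal R_1G,\dots$ in turn, put $\psi=\psi_1\circ\dots\circ\psi_m$, and approximate $G$ uniformly by a smooth toric function.
\end{proof}

\medskip
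\noindent{\bf An order relation.}
Let $V\subset\C^m$ be open. Hamiltonians $F=(F_t)_{t\in[0,1]}$ are compactly supported in $V$, and $\iota_{X_F}\omega_0=dF$. We write $\phi^t_F$ for the flow and $\phi_F=\phi^1_F$. The product $F\#G=F+G\circ(\phi^t_F)^{-1}$ generates $\phi^t_F\phi^t_G$. The \emph{speed} of a family $F^s$ is
\[\spd(F^s)=\Big(\int_0^1\partial_sF^s_t\circ\phi^t_{F^s}\,dt\Big)\circ\phi_{F^s}^{-1}.\]
It is the compactly supported Hamiltonian generating the path $s\mapsto\phi_{F^s}$. In particular it vanishes if this path is constant, and
\begin{equation}\label{speed}
\spd(F^s\#G^s)=\spd(F^s)+\spd(G^s)\circ\phi_{F^s}^{-1}.
\end{equation}
We write $F\succeq_\epsilon G$ if there is a piecewise smooth family $(F^s)_{s\in[0,1]}$ from $F$ to $G$ with $F^s\ge-\epsilon$ and $\spd(F^s)\le\epsilon$. This relation is modelled on the order of \cite{EP}. It produces embeddings through the graph construction of Lalonde and McDuff \cite{LM}. Put
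\[W(F)=\{(z,y,t)\in V\times\R\times(0,1)\mid0<y<F_t(z)\},\]
with the form $\omega_0+dy\wedge dt$.

\begin{lem}\label{graph}
If $F\succeq_\epsilon G$, then $W(G+2\epsilon)$ embeds symplectically into $W(F+3\epsilon)$.
\end{lem}

\begin{proof}
Let $E^s=F^{1-s}+(2+s)\epsilon\ge\epsilon$ and
\[k^s_t=\Big(\int_0^t\partial_sE^s_r\circ\phi^r_{E^s}\,dr\Big)\circ(\phi^t_{E^s})^{-1}.\]
Then $k^s_0=0$, $k^s_1\ge0$ and $\partial_tk=\partial_sE+dE(X_k)$. Let $\kappa(y)$ be smooth and nondecreasing, zero near $y=0$ and one for $y\ge\epsilon/2$. The Hamiltonian $\kappa(y)k^s_t(z)$, with time $s$, generates
\[\dot z=\kappa X_k,\qquad\dot y=\kappa\,\partial_tk,\qquad\dot t=-\kappa'k .\]
This field follows the moving graph $y=E^s_t(z)$ and vanishes near $y=0$. Moreover $\dot t=0$ at $t=0$ and $\dot t\le0$ at $t=1$. So its flow takes $W(E^0)$ into $W(E^1)$.
\end{proof}

Below, $\eta>0$ is a small number, and $O(\eta)$ denotes a quantity bounded by a constant times $\eta$. The constant may depend on the integer $k$ of Theorem \ref{main3}, but on no other choice. We abbreviate $\succeq_{O(\eta)}$ to $\succeq$. This relation is transitive, and it is compatible with $\#$ by \eqref{speed}. Linear interpolation shows that $F\succeq G$ whenever $G\ge-O(\eta)$ and $F\ge G-O(\eta)$. These rules will be used a bounded number of times.

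\medskip
\noindent{\bf Four half turns.}
Let $\Delta=\{p_1\le\ell(p')\}$ be a strict lower polytope with $\mu^{-1}(\Delta)\subset V$, where $\ell$ is a minimum of affine functions. Put
\[\tau=(\ell-p_1)_+,\qquad\Delta^\flat=\{2p_1\le\ell\},\qquad h^\flat(p_1,p')=h(2p_1,p').\]
Fix a smooth toric $\tilde\tau\ge0$, compactly supported in $V$ and within $\eta$ of $\tau$, which has the form $\tilde\ell(p')-p_1$ near $\Delta$. It is obtained by taking $\tilde\ell$ slightly larger than $\ell$ and smoothing the positive part.

Let $\jmath(\zeta)$ be the point with action $2\hat y(\zeta)$ and angle $\hat t(\zeta)/2$, where \eqref{tray} is defined on a large disc. Then $\jmath$ is an area preserving embedding into the open upper half plane, with
\begin{equation}\label{half}
\pi|\jmath(\zeta)|^2\le2\pi|\zeta|^2+2\delta .
\end{equation}
Let $J=\jmath\times\mathrm{id}_{\C^{m-1}}$. For a function $h$ compactly supported in $X_{\Delta^\flat}$, put $h^+=h\circ J^{-1}$, extended by zero, and $h^-(z_1,z')=h^+(-z_1,z')$. For small $\delta$ these functions are supported in $X_\Delta$.

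\begin{lem}\label{twist}
Let $h_1,h_2$ be continuous on $\Delta^\flat$, and assume that
\[H=h_1+h_2+4\tau^\flat\]
satisfies the hypotheses of Lemma \ref{comp} on $\Delta^\flat$. Given $\eta$, let $\beta:(\Delta^\flat)^\circ\to[0,1]$ be smooth, compactly supported and equal to $1$ on a sufficiently large compact set. Then let $\delta$ be sufficiently small. If $F_0,F_1\ge-O(\eta)$ are Poisson commuting autonomous Hamiltonians with
\begin{equation}\label{gap}
F_0-F_1\ge(\beta h_1)^++(\beta h_2)^--O(\eta),
\end{equation}
then $F_0\#2\tilde\tau\succeq F_1$.
\end{lem}

\begin{proof}
Take $G$ and $\psi$ from Lemma \ref{comp}, and a compactly supported Hamiltonian isotopy $\psi_r$ from the identity to $\psi$. We require $\beta=1$ near the moment image of its support. Replace $G$ by $\beta G$. Then
\begin{equation}\label{cut}
G\circ\psi-G\le\beta H+\eta ,
\end{equation}
because where $\beta<1$ the left side is zero and $H\ge-\eta$. Put $\Psi_r=J\psi_rJ^{-1}$, extended by the identity. Let $b$ and $h$ be smooth toric functions, supported in $\operatorname{supp}\beta$, within $\eta$ of $\beta\tau^\flat/2$ and $\beta h_2$ respectively.

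On $X_\Delta$ the map $R=\phi_{\tilde\tau/2}$ sends $z_1$ to $-z_1$ and rotates the other coordinates. So, for toric functions $c$ supported in $\operatorname{supp}\beta$, we have $c^\pm\circ R=c^\mp$. All the smooth functions $c^\pm$ Poisson commute. By \eqref{half}, $b^++b^-\le\tilde\tau/2+O(\eta)$. Hence, for $0\le s\le1$,
\[T_s=(\tilde\tau/2)\,\#\,\big(-s(b^++b^-)\big)=\big(\tilde\tau/2-s(b^++b^-)\big)\circ(\phi^t_{\tilde\tau/2})^{-1}\ge-O(\eta).\]
Define
\[U(s,c)=(T_s\circ\phi_{c^+}^{-1})\,\#\,T_s .\]
Then $U(s,c)\ge-O(\eta)$, \emph{however large $c$ is}, and
\begin{equation}\label{end}
\phi_{U(s,c)}=\phi_{(c-2sb)^+-(c+2sb)^-}\circ R^2 .
\end{equation}
Put $c_0=\beta\tilde\ell$, $c_1=-G-h-6b$, $c_2=G+2b$, and
\[Z^s=U(s,c_0+sc_1)\ \#\ \big(U(s,-c_0+sc_2)\circ\Psi_1\big)\ge-O(\eta).\]

We first check that $2\tilde\tau\succeq Z^0$. The family $U(0,rc_0)\#U(0,-rc_0)$, $0\le r\le1$, starts at $2\tilde\tau$ and has constant end map $R^4$. On the support of the isotopy $\Psi_r$ we have $R^2=\phi_{\tilde\ell}=\phi_{c_0^+}$. So $\phi_{U(0,-c_0)}$ is the identity there, and it commutes with $\Psi_r$. The family $U(0,c_0)\#(U(0,-c_0)\circ\Psi_r)$ therefore has constant end map too, and it ends at $Z^0$. Both families are nonnegative.

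Next we compute the speed of $Z^s$. Let $g_s$ be the end map of its first factor. By \eqref{end}, $g_s$ preserves every $c^\pm$ with $c$ toric. By \eqref{speed}, \eqref{end} and \eqref{cut},
\begin{align*}
\spd(Z^s)&=\big((G\circ\psi-G-h-8b)^++h^-\big)\circ g_s^{-1}\\
&\le(\beta h_1)^++(\beta h_2)^-+O(\eta).
\end{align*}
Let $F_s=(1-s)F_0+sF_1$. Its flow preserves $F_1-F_0$, so \eqref{gap} gives
\[\spd(F_s\#Z^s)=\big(F_1-F_0+\spd(Z^s)\big)\circ\phi_{F_s}^{-1}\le O(\eta).\]
Thus $F_0\#2\tilde\tau\succeq F_0\#Z^0\succeq F_1\#Z^1\succeq F_1$.
\end{proof}

\section{Cartan domains and neighbourhoods of curves}\label{model}

Let $M$ be an irreducible HSSCT, in its Borel--Weil embedding. The complement $M_0$ of the cut locus of a point is the big Bruhat cell, so $M_0=M\setminus\{Z_0=0\}$ in suitable unitary homogeneous coordinates. By the symplectic duality of Di Scala and Loi \cite[Theorem 1.1]{DL}, which is also the source of the lower bound in \cite{LMZ},
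\begin{equation}\label{dual}
(\Omega,\omega_0/\pi)\cong(M_0,\omega).
\end{equation}
Let $C\subset M$ be the smooth curve cut out by $m$ general hyperplanes, and let $\Sigma=C\cap M_0$. Its area is $d$. Normalize $d^c$ by $d^c\log|w|^2=dt$. Then $\omega=dd^c\Phi$ on $M_0$, with the proper function $\Phi=\log\sum|Z_i/Z_0|^2$. Put $\alpha=d^c\Phi|_\Sigma$, $V=\{|p|<1\}\subset\C^m$ and
\[Y=\big(\Sigma\times V,\ \omega_0+d((1-|p|)\alpha)\big).\]
The next lemma is a version, inside $M_0$, of constructions of Biran \cite{Bi01} and Witt Nystr\"om \cite[Theorem B]{WN}.

\begin{lem}\label{tube}
Every relatively compact open set $Y'\subset Y$ satisfies $Y'\emb M_0$. In particular $X_{S(1,\dots,1,d)}\emb M_0$.
\end{lem}

\begin{proof}
Let $\zeta:M_0\to\C^m$ be the affine equations of $\Sigma$, and put
\[\Phi_\epsilon=\log(e^\Phi+|\zeta/\epsilon|^2).\]
This is the Fubini--Study potential of another Hermitian norm. So it is strictly plurisubharmonic, and $\Phi_\epsilon-\Phi$ is bounded.

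Near a compact part of $\Sigma$ use the coordinates $(x,v)$, where $x$ is a smooth retraction onto $\Sigma$ and $v=\zeta/\epsilon$. As $\epsilon\to0$, the complex structure tends to the product structure and $\Phi_\epsilon$ tends to $\Phi_0=\log(e^{\Phi(x)}+|v|^2)$. The convergence is smooth on compact subsets of $\Sigma\times\C^m$. In the coordinates $z=v/\sqrt{\pi(e^\Phi+|v|^2)}\in V$ we have
\[d^c\Phi_0=(1-|p|)\alpha+\sum p_i\,d\theta_i .\]
By Moser's argument, for small $\epsilon$ the set $Y'$ embeds into $(M_0,dd^c\Phi_\epsilon)$ with relatively compact image.

Let $\lambda>1$ and let $c$ be large. A regularized maximum of $\Phi_\epsilon$ and $\lambda\Phi-c$ is strictly plurisubharmonic. It equals $\Phi_\epsilon$ near the image of $Y'$, and $\lambda\Phi-c$ outside a compact set. A compactly supported Moser isotopy identifies its K\"ahler form with $\lambda\omega$.

For the last assertion take a closed disc in $\Sigma$ of area $\kappa<d$, with a Darboux coordinate $w_0$ identifying it with a round disc. There $\alpha$ is the standard primitive plus an exact form $dg$. The change $z\mapsto e^{-2\pi ig}z$ removes $dg$ from the symplectic form. Then $w=\sqrt{1-|p|}\,w_0$ identifies the part of $Y$ over the open disc with $X_{S(1,\dots,1,\kappa)}$. Let $\kappa\to d$.
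\end{proof}

When $C$ has positive genus, the handle construction of \cite[Section 3]{OAI} applies to $Y$.

\begin{lem}\label{handle}
Assume that $n\ge3$ and that $C$ has positive genus. If $a_1<1$ and $\sum a_i^n<d$, then $\bigsqcup B(a_i)\emb M_0$.
\end{lem}

\begin{proof}
Put $\tau=1-|p|$ and $f=\sum(a_i-|p|)_+$. Take $\kappa<d$ close to $d$, $\rho<1$ close to $1$, and $\eta$ small. Then Lemma \ref{comp} applies to $\kappa\tau-f-2\eta$ on $\Delta=S(\rho,\dots,\rho)$. After a cutoff we obtain a toric $G_1$ and a Hamiltonian map $\psi_1$, both compactly supported in $X_\Delta$, with
\begin{equation}\label{room}
G_1\circ\psi_1-G_1<\kappa\tau-f\quad\text{on }V.
\end{equation}

Choose a nonseparating annulus $[0,\kappa]\times\T\subset\Sigma$ with area form $dy\wedge dt$. Choose a closed, compactly supported $1$-form $\gamma$ on $\Sigma$ equal to $dt$ near the annulus. As in Lemma \ref{tube}, we may assume that $\alpha=(y+c)\,dt$ there, with $c$ constant. For compactly supported toric $G$, the form $\omega_0+d(\tau\alpha+G\gamma)$ has top power $n\tau\,\omega_0^m\wedge d\alpha$, so it is symplectic. With $b=c\tau+G$ and $y'=\tau y+b$, the part over the annulus is
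\[\{b\le y'\le b+\kappa\tau\}\subset V\times\R\times\T .\]
If $\psi\in\Ham(V)$ satisfies $b\circ\psi<b+\kappa\tau$, replace this part by
\[\{b\circ\psi\le y'\le b+\kappa\tau\}.\]
Glue it in by the identity near the top and by $\psi\times\mathrm{id}$ near the bottom, and call the result $Y(G,\psi)$.

Along a path of such pairs with supports in a fixed compact set, these manifolds form a smooth family which is constant outside a compact set. Since $m\ge2$, we have $H^2_c(\Sigma\times V)=0$. So they are all symplectomorphic, by Moser's argument.

Start from $Y=Y(0,\mathrm{id})$. First change $G$ until $b=0$ on $X_\Delta$. Next move $\psi$ from the identity to $\psi_1$. Finally add $sG_1$ to $G$ for $0\le s\le1$, which \eqref{room} permits. By \eqref{room} again, the last manifold contains $\{g-f<y'<g\}$, where $g=b+\kappa\tau$ is toric. The map
\[(z,y,t)\mapsto(\phi^{1-t}_g(z),\ g(z)-y,\ 1-t)\]
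embeds $W(f)$ symplectically into this set. Since $X(f)\emb W(f)$ by \eqref{tray}, we conclude by \eqref{balls} and Lemma \ref{tube}.
\end{proof}

\section{The proofs of Theorems \ref{main}, \ref{main2} and \ref{main3}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main3}]
The shakings in Lemma \ref{shake}(ii) and (iii), with $j=k+4$, leave $S(1,u_2,\dots,u_m,k+4)$ unchanged. So we may assume that $P$ is a lower polytope whose outer facets satisfy $\nu_1\ge(k+4)\nu_n$. Add a small multiple of $(k+4,1,\dots,1)$ to each $\nu$ and dilate slightly. This replaces $P$ by an arbitrarily close larger polytope with the same property, so we may also assume that $P$ is strict.

Write $P=\{p\in\Delta,\ 0\le y\le A(p)\}$, and extend $A$ by zero. Then $\Delta$ is a strict lower polytope. On $\Delta$ the function $A$ is concave, has $p_1$-slopes at most $-(k+4)$, and vanishes on $\partial_+\Delta$. Let $\ell,\tau$ belong to $\Delta$, and let $\ell_0,\tau_0$ belong to $\Delta_0=S(1,u_2,\dots,u_m)\subset\Delta$. Put
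\[A_1=A-(k+2)\tau_0,\qquad A_2=A_1-2\tau .\]
Since $\tau_0$ is convex on $\R^m_+$, the function $A_1$ is concave on $\Delta$. The function $A_2$ is nonincreasing in $p_1$ and vanishes on $\partial_+\Delta$, so it is nonnegative. Let $g$ be the positive multiple of $\tau_0^\flat$ with
\[\int g=\int A_1 .\]
Let $V$ be a small toric neighbourhood of $\mu^{-1}(\Delta)$ and fix $\eta>0$. Tildes denote smooth toric approximations within $\eta$, compactly supported in $V$. We take $\tilde\tau$ and $\tilde\tau_0$ as in Section \ref{ham}, and $\tilde g$ with compact support in $(\Delta_0^\flat)^\circ$.

We apply Lemma \ref{twist} twice. The two cutoffs $\beta,\beta_0$ are chosen first, both equal to $1$ on $\operatorname{supp}\tilde g$. Then one small $\delta$ is chosen for both applications.

\smallskip
\emph{Step 1: the polytope $\Delta$.} Take $h_1=A_2^\flat-g$ and $h_2=A_2^\flat$. Then $H=2A_1^\flat-g$ is concave on $\Delta^\flat$, has integral zero, and vanishes on the outer boundary. Let $F_1=\tilde g^+$ and $F_0=h^++h^-$, where $h$ is a smooth toric approximation of $\beta A_2^\flat$ supported in $\operatorname{supp}\beta$. These Hamiltonians commute and satisfy \eqref{gap}. Since $A_2$ is nonnegative, uniformly continuous and nonincreasing in $p_1$, \eqref{half} gives $F_0\le\tilde A_2+O(\eta)$. Hence
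\begin{equation}\label{one}
\tilde A_2+2\tilde\tau=\tilde A_2\#2\tilde\tau\succeq F_0\#2\tilde\tau\succeq\tilde g^+ .
\end{equation}

\emph{Step 2: the simplex $\Delta_0$.} Put $E=k\tau_0+g-f$. The wall $2p_1=\ell_0$ divides $\Delta_0$ into $\Delta_0^\flat$ and the simplex $Q$ with vertices
\[e_1/2,\ e_1,\ u_2e_2,\ \dots,\ u_me_m .\]
The function $E$ is concave on each of the two pieces. It is nonnegative at the vertices of $Q$, because $2f(e_1/2)\le k$. So $E\ge0$ on $Q$, and in particular on the wall.

We have $Q^*=\Delta_0^\flat$. Take
\[h_1=E|_{\Delta_0^\flat},\qquad h_2=-(-E|_Q)^*\ge0 .\]
Then $H=h_1+h_2+4\tau_0^\flat$ is concave and nonnegative on the wall, and
\[\int H=\int E+2\int\tau_0=\int A-\int f\ge0 .\]
We require in addition that $\beta_0=1$ on $\{h_1\le-\eta\}$, and that $\delta$ is so small that $\operatorname{supp}\beta_0\subset\{p_1\le\ell_0/2-2\delta\}$.

Apply Lemma \ref{rear} to $-E|_Q$. It gives embeddings $i_{p'}$ of the discs of area $\ell_0/2-2\delta$ into the annuli $\{\ell_0/2<p_1<\ell_0\}$, along which $E\ge h_2-\eta$. By Lemma \ref{ext} there is a sliced isotopy $\chi_r$, supported in $X_{\Delta_0}$, whose end map $\chi$ satisfies
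\[\chi_{p'}\circ\jmath=\text{inclusion},\qquad\chi_{p'}\circ(-\jmath)=i_{p'}\]
on these discs. Outside the images of the discs under the inclusion and $i_{p'}$ we have $E\ge-\eta$. Therefore
\[\tilde g\circ\chi=\tilde g^+,\qquad E\circ\chi\ge(\beta_0h_1)^++(\beta_0h_2)^--\eta .\]
Now apply Lemma \ref{twist} to the commuting Hamiltonians $F_0=(\tilde g+k\tilde\tau_0)\circ\chi$ and $F_1=\tilde f\circ\chi$. We get
\[\tilde g^+\ \#\ (k\tilde\tau_0\circ\chi)\ \#\ 2\tilde\tau_0\succeq\tilde f\circ\chi .\]
Because $k$ is an integer, $\phi_{k\tilde\tau_0}$ agrees on $X_{\Delta_0}$ with the time-one map of a function of $p'$. So it commutes with every $\chi_r$, and the nonnegative family $k\tilde\tau_0\circ\chi_r$ has speed zero. Thus
\begin{equation}\label{two}
\tilde g^+\,\#\,(k+2)\tilde\tau_0\succeq\tilde f\circ\chi .
\end{equation}

\emph{Step 3: the embedding.} The toric function
\[\tilde A=\tilde A_2+2\tilde\tau+(k+2)\tilde\tau_0\]
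is within $O(\eta)$ of $A$. By \eqref{one} and \eqref{two}, $\tilde A\succeq_\epsilon\tilde f\circ\chi$ for some $\epsilon=O(\eta)$, and we may take $\epsilon\ge\eta$. By \eqref{tray} and Lemma \ref{graph},
\[X(f)\hookrightarrow W(\tilde f+2\epsilon)\cong W(\tilde f\circ\chi+2\epsilon)\hookrightarrow W(\tilde A+3\epsilon).\]
Given $\lambda>1$, the last set lies in $X_{\lambda P}$ when $V$ and $\eta$ are small. So $X(f)\emb X_P\emb\T_P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{dual}, (b) implies (a).

Assume (a), with $n\ge3$. Slightly larger balls still pack $Q_n$, so the volume gives $\sum a_i^n<2$, and \eqref{lmz} gives $a_1<1$. For the remaining inequality we may assume $N\ge3$, and we follow Gromov \cite{Gr}. Three general points of $Q_n$ lie on exactly one conic, cut out by the plane they span. The corresponding three-point Gromov--Witten invariant of degree $2$ equals $1$ (see \cite{Be}). Choose a compatible almost complex structure which is standard on the first three enlarged balls. There is a stable holomorphic curve of area $2$ through their centres. By the monotonicity inequality it has area more than $a_i$ in the $i$-th enlarged ball. This proves (c).

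Now assume (c). By adding small balls we may suppose $N\ge3$. The inequalities are strict, so it is enough to prove $\bigsqcup B(a_i)\emb M_0$ and apply this to slightly larger balls. Put $x=a_3$ and
\begin{gather*}
f_0=(a_1-|p|)_++(a_2-|p|)_+,\qquad f=\sum_{i\ge3}(a_i-|p|)_+,\\
P_1=\{(p,y)\in\R^n_+\mid f_0(p)\le y\le2(1-|p|)\}.
\end{gather*}
The sets $X(f_0)$ and $\T_{P_1}$ are disjoint subsets of $X_{S(1,\dots,1,2)}$. By \eqref{balls} and Lemma \ref{tube}, it remains to show that
\begin{equation}\label{goal}
X(f)\emb\T_{P_1}.
\end{equation}
The volume inequality says that $\int f<\vol P_1<2/n!$.

\smallskip
\emph{Case 1: $x\le1/2$ and $n\ge5$.} Since $2-a_1-a_2>x$, the polytope $\Sh_{e_n}P_1$ contains $S(1,\dots,1,x)$. Exchange the last two coordinates, and then shake along $e_2-2e_n$ and $e_3-4e_n$. Since $m\ge4$, \eqref{simplex} shows that the result contains $S(1,x,\dots,x,4)$. As $f(e_1/2)=0$, Theorem \ref{main3} with $k=0$ and Lemma \ref{shake} give \eqref{goal}.

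\smallskip
\emph{Case 2: $1/2<x<2/3$ and $n\ge10$.} From $a_1+a_2\le2-x$ and $a_2\ge x$ we get
\begin{equation}\label{big}
f_0(ue_i)\le(2-2x-u)_+\qquad\text{for }u\ge x .
\end{equation}
Define $K_1=2$ and $K_i=\lfloor3K_{i-1}/2\rfloor$, so that
\[K_1,\dots,K_9=2,\ 3,\ 4,\ 6,\ 9,\ 13,\ 19,\ 28,\ 42 .\]
Put $\sigma=3x/2<1$ and, for $2\le i\le m$,
\[\gamma_i=\frac4{3K_{i-1}-2}\le1,\qquad u_i=\frac{K_{i-1}}{K_i}\,\sigma^{\gamma_i}.\]
We have $2/3\le K_{i-1}/K_i\le3/4$. Also $K_i-1\ge\frac32(K_{i-1}-1)$, which gives $\sum\gamma_i\le1+\frac47+\frac25+\frac45<3$. Hence
\begin{equation}\label{us}
x\le u_i\le\frac34,\qquad u_2\cdots u_m\ge\frac{2\sigma^3}{K_m}.
\end{equation}
Bernoulli's inequality gives
\[(K_i-1)u_i\le\big(K_{i-1}-\tfrac23\big)\big(1-\gamma_i(1-\sigma)\big)=K_{i-1}-2+2x .\]
Together with $K_iu_i\le K_{i-1}$ and \eqref{big}, this yields
\begin{equation}\label{chord}
K_{i-1}-K_iu_i\ge f_0(u_ie_i).
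\end{equation}

Let $P_i=\Sh_{e_i-K_ie_n}P_{i-1}$ for $2\le i\le m$. We claim that $P_i$ contains a point above each of $u_2e_2,\dots,u_ie_i$, and contains the set
\[D_i=\{p_2=\dots=p_i=0,\quad f_0(p)\le y\le K_i(1-|p|)\}.\]
This is clear for $i=1$. Assume it for $i-1$. Points with $p_i=0$ are kept by the shaking. This applies to the earlier points and to the bottom of $D_i$. A top point $(p,K_i(1-|p|))$ of $D_i$ is the projection of the point $(p+(1-|p|)e_i,0)$ of $D_{i-1}$. So $D_i\subset P_i$ by convexity. By \eqref{chord}, the segment from $(0,K_{i-1})$ to $(u_ie_i,K_{i-1}-K_iu_i)$ lies in $D_{i-1}$. It starts on $\{p_i=0\}$ and has the direction of the shaking, so it lies in $P_i$. This proves the claim.

Since $f_0(0)<2$, it follows that
\begin{equation}\label{supply}
P=\Sh_{e_n}P_m\supset S(1,u_2,\dots,u_m,K_m-2).
\end{equation}
Moreover $\vol P=\vol P_1$, and $\T_P\emb\T_{P_1}$ by Lemma \ref{shake}.

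By \eqref{us}, $f$ vanishes outside $S(x,u_2,\dots,u_m)$. Apply Lemma \ref{flat} to this simplex. We get $X(f)\emb X(\hat f)$ with
\[\hat f(0)\le\frac{K_m}{x\sigma^3}+\frac23+\frac34(m-1).\]
The function $\hat f$ is convex, $\hat f(xe_1)=0$, and $(2x-1)/x\le1/2$. So
\[2\hat f(e_1/2)\le\frac{2x-1}x\,\hat f(0)\le\frac{8(2x-1)}{27x^5}\,K_m+\frac13+\frac38(m-1).\]
The coefficient of $K_m$ is largest at $x=5/8$, where it equals $\frac2{27}(\frac85)^5<\frac79$. Furthermore
\begin{equation}\label{ten}
\frac79K_m+\frac13+\frac38(m-1)\le K_m-6\qquad\text{for }m\ge9 .
\end{equation}
Indeed both sides equal $36$ for $m=9$, and $K_m$ increases by at least $21$ at each later step. Thus $2\hat f(e_1/2)\le K_m-6$. By \eqref{supply}, Theorem \ref{main3} applies with $k=K_m-6$. It gives $X(\hat f)\emb\T_P$, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By \eqref{dual} it is enough to prove necessity for $M$ and sufficiency for $\Omega$. The quadrics are covered by Theorem \ref{main}.

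For $\CP^n$, necessity follows from the volume and from Gromov's two-ball theorem \cite{Gr}. Sufficiency is \cite[Theorem 1.1]{OAI}: for $n\ge3$, closed balls with $\sum a_i^n<1$ and $a_1+a_2<1$ pack the open ball of capacity $1$.

For the other spaces, necessity follows from the volume and \eqref{lmz}. Write $c_1(M)=r[\omega]$, with $r$ a positive integer. By Kobayashi and Ochiai \cite{KO}, $r\ge n$ occurs only for projective spaces and quadrics. Adjunction then gives
\[2\operatorname{genus}(C)-2=d(n-1-r)\ge0 .\]
Lemma \ref{handle}, applied to slightly larger balls, proves sufficiency.
\end{proof}

\noindent{\bf Final remarks on the remaining quadrics}

\noindent
One expects condition (c) of Theorem \ref{main} to be sufficient for all $n\ge3$. We have not proved this for $n=3,4$, nor for $5\le n\le9$ when $a_3>1/2$. In the latter range the only step that fails is the numerical inequality \eqref{ten}. The smallest dimensions seem to need a further idea. For $n=2$ the statement is false, because exceptional spheres give additional obstructions \cite{MP,Bi97}.

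\end{document}
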